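\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title[H\"older structures and analytic dimension 1]
{H\"older differentiable structures, and embeddings of spaces with
analytic dimension $1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

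\begin{abstract}
Let $X$ be a metric space of finite Assouad--Nagata dimension, and let
$x:X\to\R^k$ be a Lipschitz map whose fibers contain no rectifiable curve in
any weak tangent. We show that $x$ defines a $C^{1,\al}$ structure on $X$.
If $X$ is bounded and doubling, then its metric is given by a ball-box formula
for a H\"older field of $k$-planes. If $k=1$, then $X$ bilipschitz embeds in
$L^1$, whatever its topological dimension, and its finite subsets embed with
bounded distortion in every Banach space that is not superreflexive.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Cheeger \cite{Ch}, a PI space (a doubling metric measure space
with a Poincar\'e inequality \cite{HK}) is covered, up to a null set, by charts
with respect to which Lipschitz functions are differentiable almost
everywhere. The dimension of the charts is called the \emph{analytic
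dimension}. This structure is only measurable, and finer information has
mostly been extracted from the way a particular example is built:
\begin{enumerate}
\item In Carnot groups, the underlying manifold supplies smooth functions and
the ball-box theorem.
\item Laakso spaces and other inverse limits of graphs \cite{La,CK15} embed in
$L^1$, by a diffusion of cuts on the approximating graphs \cite{CK13}.
\end{enumerate}
Kleiner and Schioppa \cite{KS} constructed PI spaces $X_\infty$ with analytic
dimension $1$ and any given topological dimension $n\geq2$. These are neither
manifolds nor inverse limits of graphs, so neither method applies.

We show here that smooth functions, a ball-box theorem and, in dimension $1$,
the embedding in $L^1$ all follow from one qualitative property of the chart,
which is shared by all of these examples. No measure is involved.

A \emph{weak tangent} of a $1$-Lipschitz map $x:X\to\R^k$ is an ultralimit of
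pointed rescalings $\lambda_i(x-x(p_i)):(\lambda_iX,p_i)\to\R^k$, where
$\lambda_i>0$ and $p_i\in X$ are arbitrary. When $X$ is doubling, these are the
usual Gromov--Hausdorff limits.

\begin{definition}\label{def_chart}
A $1$-Lipschitz map $x:X\to\R^k$ is a {\bf uniform chart} if no weak tangent of
$x$ is constant on a nonconstant rectifiable curve.
\end{definition}

\begin{theorem}\label{thm_structure}
Let $X$ have finite Assouad--Nagata dimension, and let $x:X\to\R^k$ be
$1$-Lipschitz. The following are equivalent:
\begin{enumerate}
\item $x$ is a uniform chart.
\item There are $\al\in(0,1)$ and $A<\infty$ with the following property. For
every $1$-Lipschitz $\psi:X\to\R$ and every $r>0$, there are
$\varphi:X\to\R$ and $h:X\to\R^k$ such that $|\varphi-\psi|\leq r$,
$|h|\leq A$, and for all $p,q\in X$, writing $d=d(p,q)$,
\begin{align*}
|h(q)-h(p)|&\leq A\min\{1,(d/r)^\al\},\\
|\varphi(q)-\varphi(p)-h(p)\cdot(x(q)-x(p))|&\leq A\,d\,\min\{1,(d/r)^\al\}
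\end{align*}
(see Section~\ref{sec_holder}).
\end{enumerate}
If $X$ is bounded and doubling, then they are also equivalent to:
\begin{enumerate}
\setcounter{enumi}{2}
\item For some $N$ and some $\beta\in(0,1)$, there are a map $y:X\to\R^N$ and
a $\beta$-H\"older map $H:X\to\Hom(\R^k,\R^N)$ such that
\[
d(p,q)\approx|x(q)-x(p)|+\bigl|y(q)-y(p)-H(p)(x(q)-x(p))\bigr|^{\frac1{1+\beta}}
\]
(see Section~\ref{sec_ballbox}).
\end{enumerate}
\end{theorem}

In the situation of (3), every fiber of $x$ is bilipschitz to a snowflake of a
subset of $\R^N$. So the snowflaked directions in the construction of
\cite{KS} are a general feature. If $X$ is also quasiconvex, then its metric is
comparable to the Carnot--Carath\'eodory distance of the H\"older plane field
$dy=H\,dx$ on the image of $(x,y)$; see Corollary~\ref{cor_cc}. This is a
counterpart to the recent construction of PI spaces from non-smooth plane
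fields by Eriksson-Bique and Le Donne \cite{EL}.

Our second theorem concerns the case $k=1$.

\begin{theorem}\label{thm_embedding}
Let $X$ have finite Assouad--Nagata dimension and a uniform chart $x:X\to\R$.
There is a $D<\infty$ such that:
\begin{enumerate}
\item $X$ embeds with distortion at most $D$ in an $L^1$ space (see
Section~\ref{sec_l1}).
\item Every finite subset of $X$ embeds with distortion at most $D$ in every
Banach space that is not superreflexive (see Section~\ref{sec_esa}).
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor_ks}
For every $n\geq2$, the space $X_\infty$ of \cite{KS} bilipschitz embeds in
$L^1$. Its finite subsets embed with bounded distortion in a Banach space $B$
if and only if $B$ is not superreflexive.
\end{corollary}

The closest earlier result is the theorem of Cheeger and Kleiner \cite{CK13}
that a metric space with a Lipschitz light map to $\R$ embeds in $L^1$; see
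\cite{EJ} for a recent application. Such spaces satisfy the hypotheses of
Theorem~\ref{thm_embedding} (Lemma~\ref{lem_light}). However, their fibers are
uniformly disconnected, so they have topological dimension at most $1$, and
this disconnectedness is the basis of the proof in \cite{CK13}.
Theorem~\ref{thm_embedding} shows that only the \emph{rectifiable} curves in
the fibers need to be excluded.

Part (2) strengthens the conclusion of \cite{CK13} even for Lipschitz light
maps. Embeddings into arbitrary non-superreflexive spaces were obtained for
trees \cite{Bo}, for diamond and Laakso graphs \cite{JS,OR}, and for iterates of
a fixed bundle graph \cite{Sw}, in each case from the recursive structure of
the graphs. The recent $L^1$ embedding theorems for planar graphs and graphs
of bounded treewidth \cite{OA} have hypotheses of a different kind.

The Heisenberg group has a uniform chart with $k=2$ and does not embed in
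$L^1$ \cite{CK10}, so Theorem~\ref{thm_embedding} is special to $k=1$. Some
uniformity is also necessary. The Cayley graph of the integer Heisenberg group
is a PI space with analytic dimension $1$, but it does not embed in $L^1$,
since its asymptotic cone does not. In particular, our results do not cover all
PI spaces. We leave open the following natural weakening of the hypothesis.

\begin{question}
Let $X$ be doubling, and suppose that no weak tangent of $X$ carries a nonzero
measure with two independent Alberti representations. Does $X$ embed in $L^1$?
\end{question}

\subsection*{Organization of the paper}
Section~\ref{sec_overview} fixes notation and describes the arguments.
Section~\ref{sec_chains} restates Definition~\ref{def_chart} in terms of finite
chains. Theorem~\ref{thm_structure} is proved in
Sections~\ref{sec_onescale}--\ref{sec_ballbox}, and
Theorem~\ref{thm_embedding} in Sections~\ref{sec_l1} and~\ref{sec_esa}.
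Section~\ref{sec_examples} treats the examples and proves
Corollary~\ref{cor_ks}.

\section{Overview of the proofs}\label{sec_overview}

{\bf Standing assumptions:} Through Section~\ref{sec_esa}, $x:X\to\R^k$ is
$1$-Lipschitz and $X$ has finite Assouad--Nagata dimension. By
\cite[Prop.~2.5]{LS}, the latter means that there are $n\geq0$ and $c\geq1$
such that, for every $s>0$, $X$ has a cover $\U$ with these properties:
\begin{itemize}
\item Every member of $\U$ has diameter at most $cs$.
\item $\U$ is a union of $n+1$ families, in each of which distinct members are
at distance at least $s$.
\end{itemize}
We call $\U$ an {\bf $s$-cover}. A member $U$ is {\bf active} at $p$ if
$\dist(p,U)<s/2$. At most $n+1$ members are active at any point. Doubling
spaces have finite Assouad--Nagata dimension \cite{LS}.

\subsection*{Jets}
A {\bf jet} is a pair $(\varphi,h)$ of maps $\varphi:X\to\R$ and $h:X\to\R^k$.
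Its {\bf error} is
\[
E(p,q)=\varphi(q)-\varphi(p)-h(p)\cdot(x(q)-x(p)).
\]
The jet is {\bf $(\eps,r)$-flat} if
\[
|h(q)-h(p)|\leq\eps\quad\text{and}\quad|E(p,q)|\leq\eps\,d(p,q)
\qquad\text{whenever }d(p,q)\leq r .
\]
It has {\bf size $A$ at scale $r$} if $|h|\leq A$ and the two displayed
inequalities in Theorem~\ref{thm_structure}(2) hold. In that case $\varphi$ is
$2A$-Lipschitz.

\subsection*{Discussion of the proofs}
We first approximate a Lipschitz function by one that varies slowly along the
fibers of $x$. This is done by minimizing over chains, with a low cost for
length and a high cost for changing $x$. Flattening of this kind is familiar
from work on unrectifiable spaces \cite{Ba,AGPP}; for constant $x$, compare
also the characterizations of snowflakes in \cite{TW}.

The next step is to smooth in the remaining directions, although $X$ has no
flow along which to average. We write the function as $G(p,x(p))$, where $G$ is
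defined on $X\times\R^k$ and depends only weakly on $p$, and we mollify $G$ in
the second variable. The result is a jet with small error at a smaller scale.
The error is locally the increment of a function with small Lipschitz
constant, so the same procedure applies to it. Iterating gives a power rate.

To embed $X$, one adds up bump functions at all scales, as in Assouad's theorem
\cite{As}. The difficulty is that their Lipschitz constants add up too. For
$C^{1,\al}$ bumps the errors are summable, and only the sum of the derivatives
needs to be controlled. When $k=1$, the derivative of a map to $L^1[0,1]$ at a
point is a single element of $L^1[0,1]$. We keep it equal to a probability
density by updating it multiplicatively, as in a Riesz product. This takes the
place of the diffusion of cuts in \cite{CK13}.

Each update moves mass across the median of the current density, so that it is
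detected by the integral over an initial interval. This lets us pass to any
non-superreflexive space. For that step we use the bases of Brunel and
Sucheston \cite{BS75,BS76}, together with the idea of Ostrovskii and
Randrianantoanina \cite{OR} of assigning one block of coordinates to each
choice of signs.

\subsection*{Notational conventions}
We write $a\lesssim b$ if $a\leq Cb$, with $C$ independent of the points and
scales under consideration, and $a\approx b$ if $a\lesssim b\lesssim a$.
Whenever we rescale the metric, we rescale $x$ by the same factor.

\section{Uniform charts and chains}\label{sec_chains}

An {\bf $(L,\eps)$-vertical chain} is a sequence $p_0,\dots,p_m$ in $X$, with
$R=d(p_0,p_m)>0$, such that
\[
d(p_{i-1},p_i)\leq\eps R,\qquad \sum_i d(p_{i-1},p_i)\leq LR,\qquad
\diam x(\{p_0,\dots,p_m\})\leq\eps R .
\]

\begin{lemma}\label{lem_chains}
The map $x$ is a uniform chart if and only if for every $L$ there is an
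$\eps(L)\in(0,1)$ such that $X$ contains no $(L,\eps(L))$-vertical chain.
\end{lemma}

\begin{proof}
Suppose there are $(L,\eps_i)$-vertical chains with $\eps_i\to0$. Rescale the
$i$th chain so that $R=1$. For $t\in[0,L]$, let $\gamma_i(t)$ be its last point
at cumulative length at most $t$. Then
$d(\gamma_i(t),\gamma_i(t'))\leq|t-t'|+\eps_i$. The ultralimit of the
$\gamma_i$ is a $1$-Lipschitz curve with endpoints at distance $1$, and it lies
in a fiber of a weak tangent.

Conversely, a nonconstant rectifiable curve in such a fiber has a subarc with
distinct endpoints. Take a fine partition of the subarc, and approximate its
points in the rescaled copies of $X$. This gives $(L,\eps)$-vertical chains
with $L$ fixed and $\eps$ arbitrarily small.
\end{proof}

\begin{lemma}\label{lem_coarsen}
For $\tau\geq\eps$, an $(L,\eps)$-vertical chain has a subchain with the same
endpoints and at most $L/\tau+1$ steps, each of length at most $2\tau R$.
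\end{lemma}

\begin{proof}
Starting from $p_0$, select a point each time the length traveled since the
previous selection reaches $\tau R$. Finally, select $p_m$.
\end{proof}

\section{Smoothing at one scale}\label{sec_onescale}

\begin{proposition}\label{prop_onescale}
Let $x$ be a uniform chart. For every $\de\in(0,1)$ there are $K\geq1$ and
$\rho_0>0$ with the following property. For every $r>0$ and every
$1$-Lipschitz $\psi:X\to[-r,r]$, there is a $(3\de,\rho_0r)$-flat jet
$(\varphi,h)$ with $|\varphi-\psi|\leq2\de r$ and $|h|\leq K$.
\end{proposition}

\begin{proof}
By rescaling we may assume $r=1$. Put
\[
L=\frac2{\de^2},\qquad \eps=\eps(L),\qquad K=\frac2{\eps\de},\qquad
s=\frac{\de}{8K^2}.
\]

\emph{Step 1. Flattening along the fibers.}
Consider finite sequences $p_0,\dots,p_m$, $m\geq0$, with
$d(p_{i-1},p_i)\leq1/K$. Define the cost of such a sequence to be
\[
\sum_i\bigl(\de\,d(p_{i-1},p_i)+K|x(p_i)-x(p_{i-1})|\bigr).
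\]
Let $u(p)$ be the infimum of $\psi(p_0)+\text{cost}$ over the sequences ending
at $p$. Clearly $u\leq\psi$.

We claim that $u\geq\psi-\de$. Otherwise some sequence has
$\psi(p_0)+\text{cost}<\psi(p_m)-\de$. Then $R=d(p_0,p_m)>\de$, and the cost is
less than $2$. So the length of the sequence is at most $2/\de\leq LR$, while
its steps and the diameter of its image under $x$ are at most
$2/K\leq\eps R$. This contradicts the choice of $\eps$.

Appending one step to a sequence shows that
\begin{equation}\label{eq_u}
|u(p)-u(q)|\leq\de\,d(p,q)+K|x(p)-x(q)|\qquad\text{if }d(p,q)\leq1/K .
\end{equation}

\emph{Step 2. Separating the variables.}
For $p\in X$ and $t\in\R^k$, let
\[
G(p,t)=\inf\bigl\{u(z)+2\de\,d(p,z)+K|t-x(z)| \;:\; z\in X,\ d(p,z)\leq1/K\bigr\}.
\]
This is $K$-Lipschitz in $t$. By \eqref{eq_u}, the term indexed by $z$ is at
least
\[
u(p)+\de\,d(p,z)-K|t-x(p)|,
\]
while the term indexed by $p$ equals $u(p)+K|t-x(p)|$. Two things follow. First,
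$G(p,x(p))=u(p)$. Second, if $|t-x(p)|\leq s$, then the infimum may be
restricted to the points $z$ with $d(p,z)\leq2Ks/\de=1/(4K)$. If
$d(p,q)\leq s$, these points are also competitors for $G(q,t)$. By symmetry,
\begin{equation}\label{eq_G}
|G(p,t)-G(q,t)|\leq2\de\,d(p,q)
\end{equation}
whenever $d(p,q)\leq s$ and $t$ is within $s$ of both $x(p)$ and $x(q)$.

\emph{Step 3. Mollifying.}
Fix a smooth probability density $\eta$ on $\R^k$ supported in $B(0,s/2)$, and
let $M=K\|\nabla\eta\|_{L^1}$. Put $g(p,\cdot)=G(p,\cdot)*\eta$, so that
$|\nabla_tg|\leq K$ and $\nabla_tg$ is $M$-Lipschitz in $t$. Define
\[
\varphi(p)=g(p,x(p)),\qquad h(p)=\nabla_tg(p,x(p)).
\]
Then $|h|\leq K$ and $|\varphi-u|\leq Ks\leq\de$, so
$|\varphi-\psi|\leq2\de$.

Suppose $d=d(p,q)\leq s/2$. Then \eqref{eq_G} holds for all
$t\in B(x(q),s/2)$, and hence
\begin{align*}
|g(q,x(q))-g(p,x(q))|&\leq2\de d,\\
|\nabla_tg(q,x(q))-\nabla_tg(p,x(q))|&\leq2Md .
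\end{align*}
Combining this with Taylor's formula for $g(p,\cdot)$ gives
\[
|E(p,q)|\leq2\de d+Md^2,\qquad |h(q)-h(p)|\leq3Md .
\]
So we may take $\rho_0=\min\{s/2,\de/M\}$.
\end{proof}

\section{The H\"older differentiable structure}\label{sec_holder}

In this section we prove that (1) and (2) of Theorem~\ref{thm_structure} are
equivalent.

\begin{lemma}[Improvement of flatness]\label{lem_improve}
Let $x$ be a uniform chart. There are $\rho\in(0,\frac12)$ and $K'<\infty$ such
that for every $(\eps,r)$-flat jet $(\varphi,h)$, there is an
$(\eps/2,\rho r)$-flat jet $(\varphi',h')$ with
\[
|\varphi'-\varphi|\leq\eps r/2,\qquad |h'-h|\leq K'\eps .
\]
\end{lemma}

\begin{proof}
We may assume $\eps=r=1$. Let $\U$ be an $s$-cover with $s=1/(c+1)$. For
$U\in\U$, let $U^*$ be the set of points at which $U$ is active, so that
$\diam U^*\leq1$. Divide the functions $\max\{0,1-4\dist(\cdot,U)/s\}$ by their
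sum, which is at least $1$. This gives a partition of unity $\{\chi_U\}$ with
\[
\sum_U|\chi_U(q)-\chi_U(p)|\leq C_1d(p,q),\qquad C_1=16(n+1)/s .
\]
Choose $\de$ with $(6+4C_1)\de=\frac12$, and let $K,\rho_0$ be given by
Proposition~\ref{prop_onescale}.

Pick $p_U\in U$, and let $\psi_U=E(p_U,\cdot)$ on $U^*$. Then $|\psi_U|\leq1$.
Moreover $\psi_U$ is $2$-Lipschitz, because
\[
\psi_U(q)-\psi_U(p)=E(p,q)+(h(p)-h(p_U))\cdot(x(q)-x(p)).
\]
Extend $\psi_U$ to a $2$-Lipschitz function $X\to[-1,1]$. Apply
Proposition~\ref{prop_onescale} to $\psi_U/2$, double the resulting jet, and
add the affine jet
\[
\bigl(\varphi(p_U)+h(p_U)\cdot(x-x(p_U)),\ h(p_U)\bigr),
\]
whose error vanishes. We obtain a $(6\de,\rho_0)$-flat jet $(\varphi_U,h_U)$
such that
\[
|\varphi_U-\varphi|\leq4\de,\qquad |h_U-h|\leq K':=2K+1\qquad\text{on }U^*.
\]
Let $\varphi'=\sum_U\chi_U\varphi_U$ and $h'=\sum_U\chi_Uh_U$. Then
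$|\varphi'-\varphi|\leq4\de\leq\frac12$ and $|h'-h|\leq K'$.

Suppose $d=d(p,q)\leq\min\{\rho_0,s/4\}$. If $\chi_U$ is nonzero at $p$ or at
$q$, then $p,q\in U^*$. Writing $E'$ and $E_U$ for the errors of the new jets,
we have
\begin{align*}
E'(p,q)&=\sum_U\chi_U(p)E_U(p,q)
 +\sum_U(\chi_U(q)-\chi_U(p))(\varphi_U(q)-\varphi(q)),\\
h'(q)-h'(p)&=\sum_U\chi_U(p)(h_U(q)-h_U(p))\\
&\qquad+\sum_U(\chi_U(q)-\chi_U(p))(h_U(q)-h(q)).
\end{align*}
Therefore $|E'(p,q)|\leq(6+4C_1)\de d=d/2$ and
$|h'(q)-h'(p)|\leq6\de+C_1K'd$. The last quantity is at most $\frac12$ if
$d\leq4\de/K'$. So we may take $\rho=\min\{\rho_0,s/4,4\de/K'\}$.
\end{proof}

\begin{proof}[Proof that (1) implies (2)]
The jet $(\varphi_0,h_0)=(\psi,0)$ is $(1,r)$-flat. Iterating
Lemma~\ref{lem_improve} gives $(2^{-j},\rho^jr)$-flat jets $(\varphi_j,h_j)$.
They converge uniformly to a jet $(\varphi,h)$, with
\[
|\varphi-\varphi_j|\leq2^{-j}\rho^jr,\qquad |h-h_j|\leq2K'\,2^{-j}.
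\]
In particular $|\varphi-\psi|\leq r$ and $|h|\leq2K'$. Define $\al\in(0,1)$ by
$\rho^\al=\frac12$, and let $d=d(p,q)$. If $\rho^{j+1}r<d\leq\rho^jr$ for some
$j\geq0$, then comparison with $(\varphi_j,h_j)$ yields
\[
|h(q)-h(p)|\leq(1+4K')2^{-j},\qquad
|E(p,q)|\leq(1+2\rho^{-1}+2K')2^{-j}d,
\]
and $2^{-j}\leq2\min\{1,(d/r)^\al\}$. If $d>r$, then $|h(q)-h(p)|\leq4K'$ and
$|E(p,q)|\leq(3+2K')d$.
\end{proof}

\begin{proof}[Proof that (2) implies (1)]
Given an $(L,\eps)$-vertical chain, apply (2) to $\psi=d(p_0,\cdot)$ with
$r=R/4$. Then $\varphi(p_m)-\varphi(p_0)\geq R/2$. Summing the increments of
$\varphi$ over the subchain from Lemma~\ref{lem_coarsen}, we get
\[
\tfrac12\leq A(L/\tau+1)\bigl(\eps+2\tau(8\tau)^\al\bigr)
\qquad\text{for all }\tau\geq\eps .
\]
With $\tau=\sqrt\eps$, this fails when $\eps$ is small.
\end{proof}

\begin{corollary}[Bump functions]\label{cor_bumps}
Let $x$ be a uniform chart. There are $\al\in(0,1)$ and $A\geq1$ such that for
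every nonempty $U\subset X$ and every $s>0$, there is a jet $(\varphi_U,h_U)$
of size $A$ at scale $s$ satisfying:
\begin{enumerate}
\item $0\leq\varphi_U\leq s$, and $\varphi_U=s$ on $U$.
\item $\varphi_U(p)=0$ and $h_U(p)=0$ if $\dist(p,U)\geq s/2$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm_structure}(2) to $\psi=\dist(\cdot,U)$ with $r=s/8$. Fix
a smooth $\theta:\R\to[0,1]$ that equals $1$ on $(-\infty,\frac18]$ and $0$ on
$[\frac38,\infty)$. Put
\[
\varphi_U=s\,\theta(\varphi/s),\qquad h_U=\theta'(\varphi/s)\,h .
\]
Then (1) and (2) hold. The Lipschitz constant of $\varphi$ is bounded, so
Taylor's formula gives
\begin{align*}
|E_U(p,q)|&\lesssim|E(p,q)|+d\min\{1,d/s\},\\
|h_U(q)-h_U(p)|&\lesssim|h(q)-h(p)|+\min\{1,d/s\}.
\end{align*}
These are the required bounds, after enlarging $A$.
\end{proof}

\section{The ball-box formula}\label{sec_ballbox}

We now finish the proof of Theorem~\ref{thm_structure}. In this section $X$ is
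doubling, and we rescale so that $\diam X\leq1$.

\begin{proof}[Proof that (1) implies (3)]
For $j\geq0$ put $s_j=2^{-j}$, and take a maximal $(s_j/8)$-separated net in
$X$. By doubling, we can color the net with $M$ colors, with $M$ independent of
$j$, so that distinct points of the same color are more than $4s_j$ apart. For
each net point $z$, apply Corollary~\ref{cor_bumps} with $U=B(z,s_j/8)$ and
$s=s_j/4$. The resulting jet vanishes outside $B(z,s_j/4)$.

Adding the jets of each color gives maps $y_j:X\to\R^M$ and
$H_j:X\to\Hom(\R^k,\R^M)$. They satisfy $|y_j|\lesssim s_j$ and
$|H_j|\lesssim1$. Moreover, if $E_j$ denotes their error and $d=d(p,q)$, then
\begin{equation}\label{eq_Ej}
|H_j(q)-H_j(p)|+d^{-1}|E_j(p,q)|\lesssim\min\{1,(d/s_j)^\al\}.
\end{equation}
Suppose $s_j/2<d\leq s_j$, and choose a net point $z$ with $p\in B(z,s_j/8)$.
The coordinate of $y_j$ with the color of $z$ equals $s_j/4$ at $p$ and $0$ at
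$q$. Hence, for a constant $C$,
\begin{equation}\label{eq_Ejlower}
|E_j(p,q)|\geq d/4-C|x(q)-x(p)|.
\end{equation}

Let $\beta=\al/2$, let $J$ be a large integer, and let $\{e_i\}_{i\in\Z/J\Z}$
be the standard basis of $\R^J$. With $\R^N=\R^M\otimes\R^J$, define
\[
y=\sum_{j\geq0}s_j^\beta\,y_j\otimes e_j,\qquad
H=\sum_{j\geq0}s_j^\beta\,H_j\otimes e_j ,
\]
and let $E$ be the error of $(y,H)$. Fix $p\neq q$, and take $j$ with
$s_j/2<d\leq s_j$. For every $i\geq0$ we have
\[
s_i^\beta\min\{1,(d/s_i)^\al\}\lesssim2^{-\beta|i-j|}d^\beta .
\]
Summing \eqref{eq_Ej}, we find that $H$ is $\beta$-H\"older and
$|E(p,q)|\lesssim d^{1+\beta}$. So the right hand side in (3) is $\lesssim d$.

For the opposite inequality we may assume $|x(q)-x(p)|\leq d/(8C)$. Looking at
the $e_j$ component of $E$ and using \eqref{eq_Ejlower}, we get
\[
|E(p,q)|\geq\tfrac18d^{1+\beta}-C'\,2^{-\beta J}d^{1+\beta},
\]
with $C'$ independent of $J$. This is at least $d^{1+\beta}/16$ when $J$ is
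large.
\end{proof}

\begin{proof}[Proof that (3) implies (1)]
Let $q_0,\dots,q_l$ be the subchain of an $(L,\eps)$-vertical chain given by
Lemma~\ref{lem_coarsen}, with $\tau=\sqrt\eps$. The error of $(y,H)$ satisfies
\[
E(q_0,q_l)=\sum_i\Bigl(E(q_{i-1},q_i)
 +\bigl(H(q_{i-1})-H(q_0)\bigr)\bigl(x(q_i)-x(q_{i-1})\bigr)\Bigr).
\]
Hence $|E(q_0,q_l)|\lesssim(L/\tau+1)(\tau^{1+\beta}+L^\beta\eps)R^{1+\beta}$.
Also $|x(q_l)-x(q_0)|\leq\eps R$. For small $\eps$ this contradicts (3).
\end{proof}

By (3), the map $(x,y):X\to\R^{k+N}$ is Lipschitz and has a H\"older inverse on
its image. Thus $dy=H\,dx$ defines a H\"older field of $k$-planes along the
image. We call a curve $\gamma:[a,b]\to X$ {\bf horizontal} if
$(x,y)\circ\gamma$ is Lipschitz and is tangent to this field almost everywhere.

\begin{corollary}\label{cor_cc}
Suppose that (3) holds and $X$ is quasiconvex. Then $d(p,q)$ is comparable to
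the infimum of the lengths of $x\circ\gamma$, over all horizontal curves
$\gamma$ from $p$ to $q$.
\end{corollary}

\begin{proof}
Since $|E|\lesssim d^{1+\beta}$, every Lipschitz curve in $X$ is horizontal. So
the infimum is $\lesssim d(p,q)$.

Conversely, let $\gamma$ be a horizontal curve starting at $p$. Let $\ell$ be
the length of $x\circ\gamma$, and let $R=\max_td(p,\gamma(t))$. Then
\[
|E(p,\gamma(t))|=\Bigl|\int_a^t\bigl(H\circ\gamma-H(p)\bigr)(x\circ\gamma)'\Bigr|
\lesssim R^\beta\ell .
\]
By (3), $R\lesssim\ell+(R^\beta\ell)^{1/(1+\beta)}$, which implies
$R\lesssim\ell$.
\end{proof}

\section{The embedding in \texorpdfstring{$L^1$}{L1}}\label{sec_l1}

In this section and the next, $x:X\to\R$ is a uniform chart. For
$v\in L^1[0,1]$ we put
\[
\|v\|_*=\max_{0\leq t\leq1}\Bigl|\int_0^tv\,\Bigr|\leq\|v\|_1 .
\]

\begin{proposition}\label{prop_random}
There is a $\kappa>0$ with the following property. For every finite
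$Y\subset X$ there is a finite family $\{F^\omega\}_{\omega\in\Omega}$ of maps
from $Y$ to the step functions on $[0,1]$, such that for all $p,q\in Y$:
\begin{enumerate}
\item $\|F^\omega(p)-F^\omega(q)\|_1\leq3\,d(p,q)$ for every $\omega\in\Omega$.
\item $\|F^\omega(p)-F^\omega(q)\|_*\geq\kappa\,d(p,q)$ for at least half of the
$\omega\in\Omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $Y$ has at least two points. Let $\al$ and $A$ be as in
Corollary~\ref{cor_bumps}, and put
\[
\eps=\frac1{12(n+1)(c+1)A},\qquad \Lambda=\max\{4^{1/\al},16(n+1)\},
\]
\[
R_j=\Lambda^{-j}\diam Y,\qquad s_j=\frac{R_j}{c+1}.
\]
Choose $m$ so that $R_m$ is less than every nonzero distance in $Y$.

For $1\leq j\leq m$, let $\U_j$ be the finite $s_j$-cover of $Y$ formed by the
nonempty intersections of $Y$ with the members of an $s_j$-cover of $X$. We
treat the $\U_j$ as disjoint index sets. For $U\in\U_j$, choose $p_U\in U$, and
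let $(\varphi_U,h_U)$ be the jet from Corollary~\ref{cor_bumps} at scale $s_j$.
It vanishes wherever $U$ is not active. Let $\Omega$ be the set of all choices
of signs $\omega_U=\pm1$, for $U\in\U_1\cup\dots\cup\U_m$.

\emph{Step 1. The construction.}
Fix $\omega\in\Omega$. We define maps $F_j$ and $Z_j$ from $Y$ to the step
functions on $[0,1]$, where $Z_j$ plays the role of the derivative of $F_j$.
They will satisfy:
\begin{itemize}
\item[(a$_j$)] $Z_j(p)$ is positive and has integral $1$.
\item[(b$_j$)] If $d=d(p,q)\leq R_{j+1}$, then pointwise on $[0,1]$,
\[
|Z_j(q)-Z_j(p)|\leq\tfrac12(d/R_{j+1})^\al\,Z_j(p).
\]
\end{itemize}
We start with the constant functions $F_0(p)=x(p)$ and $Z_0(p)=1$.

Suppose that $F_{j-1}$ and $Z_{j-1}$ have been defined. For $U\in\U_j$, let
$t_U$ be the median of the density $Z_{j-1}(p_U)$, and put
\[
v_U=Z_{j-1}(p_U)\,\bigl(\mathbf 1_{[0,t_U]}-\mathbf 1_{(t_U,1]}\bigr).
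\]
Then $\int v_U=0$, $\|v_U\|_1=1$ and $\|v_U\|_*=\frac12$. Define
\begin{align*}
F_j(p)&=F_{j-1}(p)+\eps\sum_{U\in\U_j}\omega_U\,\varphi_U(p)\,v_U,\\
Z_j(p)&=Z_{j-1}(p)+\eps\sum_{U\in\U_j}\omega_U\,h_U(p)\,v_U .
\end{align*}

Let $d=d(p,q)\leq R_j$. Any point at which $U$ is active lies within $R_j$ of
$p_U$. So if $U$ is active at $p$ or at $q$, then at most two applications of
(b$_{j-1}$) give $|v_U|\leq3Z_{j-1}(p)$. It follows that
\[
|Z_j(p)-Z_{j-1}(p)|\leq3\eps(n+1)A\,Z_{j-1}(p)\leq\tfrac12Z_{j-1}(p).
\]
Together with $\int v_U=0$, this proves (a$_j$). Next,
$|h_U(q)-h_U(p)|\leq A(c+1)(d/R_j)^\al$, so
\begin{align*}
|Z_j(q)-Z_j(p)|
&\leq\bigl(\tfrac12+6\eps(n+1)A(c+1)\bigr)(d/R_j)^\al\,Z_{j-1}(p)\\
&\leq2\Lambda^{-\al}(d/R_{j+1})^\al\,Z_j(p).
\end{align*}
Since $\Lambda^\al\geq4$, this proves (b$_j$).

We set $F^\omega=F_m$. Since $0\leq\varphi_U\leq s_i$ for $U\in\U_i$, we have
\begin{equation}\label{eq_tail}
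\|F^\omega(p)-F_j(p)\|_1\leq\eps(n+1)\sum_{i>j}s_i\leq2\eps(n+1)s_{j+1}.
\end{equation}
For the rest of the proof, fix distinct $p,q\in Y$. Let $d=d(p,q)$, and take
$j\in\{1,\dots,m\}$ with $R_j<d\leq R_{j-1}$.

\emph{Step 2. The upper bound.}
By construction,
\[
F_{j-1}(q)-F_{j-1}(p)=(x(q)-x(p))\,Z_{j-1}(p)
+\eps\sum_{i=1}^{j-1}\sum_{U\in\U_i}\omega_U\,E_U(p,q)\,v_U .
\]
By (a$_{j-1}$), the first term has $L^1$ norm at most $d$. For each $i$, at most
$2(n+1)$ of the errors $E_U(p,q)$ are nonzero. So the second term has norm at
most
\[
2\eps(n+1)A(c+1)\,d\sum_{i<j}(d/R_i)^\al\leq d .
\]
By \eqref{eq_tail}, passing from $F_{j-1}$ to $F^\omega$ adds at most
$4\eps(n+1)s_j\leq d$. This proves (1).

\emph{Step 3. The lower bound.}
Choose $U\in\U_j$ containing $p$. Then $\varphi_U(p)=s_j$. Also
$\dist(q,U)\geq d-cs_j>s_j$, so $\varphi_U(q)=0$. Therefore
\[
F_j(p)-F_j(q)=w+\omega_U\,\eps s_j\,v_U ,
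\]
where neither $w$ nor $v_U$ depends on $\omega_U$. Whatever the other signs
are, one of the two values of $\omega_U$ gives
$\|F_j(p)-F_j(q)\|_*\geq\eps s_j/2$. For that value, \eqref{eq_tail} yields
\[
\|F^\omega(p)-F^\omega(q)\|_*\geq\frac{\eps s_j}2-\frac{4\eps(n+1)s_j}\Lambda
\geq\frac{\eps s_j}4\geq\frac{\eps\,d}{4\Lambda(c+1)} .
\]
This proves (2), with $\kappa=\eps/(4\Lambda(c+1))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_embedding}(1)]
Give $\Omega$ the uniform probability measure. By
Proposition~\ref{prop_random}, the map $p\mapsto(F^\omega(p))_\omega$ embeds $Y$
in $L^1(\Omega\times[0,1])$ with distortion at most $6/\kappa$. Translate these
embeddings so that they vanish at a fixed basepoint, and take their
ultraproduct over the directed set of finite subsets containing that point.
This embeds $X$ with the same distortion in an ultraproduct of $L^1$ spaces,
which is an $L^1$ space by Kakutani's representation theorem.
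\end{proof}

\section{The proof of Theorem~\ref{thm_embedding} concluded}\label{sec_esa}

We use the following theorem of Brunel and Sucheston \cite{BS75,BS76}; see
\cite[Sec.~2.1]{OR} for this formulation. For every nonreflexive Banach space
there is a space $V$, finitely representable in it, with a basis $(e_i)$ whose
finite linear combinations satisfy:
\begin{description}
\item[(SA)] Replacing two consecutive coefficients $(a_i,a_{i+1})$ by
$(a_i+a_{i+1},0)$ does not increase the norm.
\item[(IS)] $\|\sum a_ie_{k_i}\|=\|\sum a_ie_i\|$ whenever $k_1<k_2<\cdots$.
\end{description}
If $B$ is not superreflexive, then by definition some nonreflexive space is
finitely representable in $B$. Hence so is such a space $V$, and it suffices to
embed $Y$ in $V$.

We identify finite real sequences with vectors in $V$, and put
\[
N(M)=\Bigl\|\sum_{i=1}^M(e_{2i-1}-e_{2i})\Bigr\| .
\]

\begin{lemma}\label{lem_blocks}
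Let $b\in V$ be the concatenation of finite sequences $b_1,\dots,b_M$, each of
which has sum zero.
\begin{enumerate}
\item If $\|b_i\|_{\ell^1}\leq2$ for all $i$, then $\|b\|\leq2N(M)$.
\item If at least $M/2$ of the $b_i$ have an initial partial sum of absolute
value at least $1$, then $\|b\|\geq N(M)/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a\in\R^M$, let $[a]=\|\sum_ia_i(e_{2i-1}-e_{2i})\|$. By (SA), setting a
coordinate of $a$ to zero does not increase $[a]$. By convexity, neither does
multiplying it by a number in $[0,1]$. By (IS), $[\mathbf 1_S]=N(|S|)$ for every
$S\subset\{1,\dots,M\}$. The triangle inequality now gives
\[
[a]\leq2N(M)\ \text{ if all }|a_i|\leq1,\qquad
N(M)\leq4N(l)\ \text{ if }M/4\leq l\leq M .
\]

(1). A sequence with sum zero and $\ell^1$ norm at most $2$ is a convex
combination of $0$ and of differences of two unit coordinate vectors. So $b$ is
a convex combination of concatenations of such sequences. By (IS), each of these
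concatenations has norm $[a]$ for some $a\in\{0,\pm1\}^M$.

(2). Let $a_i$ be an initial partial sum of $b_i$ with the largest absolute
value. By (SA) and (IS), we can merge $b_i$ into the pair $(a_i,-a_i)$ without
increasing the norm. So $\|b\|\geq[a]$. There are $l\geq M/4$ indices $i$ for
which the $a_i$ have a common sign and $|a_i|\geq1$. Hence
$[a]\geq N(l)\geq N(M)/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_embedding}(2)]
Let $\{F^\omega\}$ be as in Proposition~\ref{prop_random}, and let
$M=|\Omega|$. Divide $[0,1]$ into consecutive intervals $I_1,\dots,I_l$ on whose
interiors all of the functions $F^\omega(p)$ are constant. Let $\Psi(p)\in V$ be
the concatenation, over $\omega\in\Omega$ in a fixed order, of the sequences
\[
\Bigl(\int_{I_1}F^\omega(p),\ \dots,\ \int_{I_l}F^\omega(p),\
-\int_0^1F^\omega(p)\Bigr).
\]
Let $d=d(p,q)$. Each block of $\Psi(p)-\Psi(q)$ has sum zero and $\ell^1$ norm
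at most $6d$. At least half of the blocks have an initial partial sum of
absolute value at least $\kappa d$, since the maximum defining $\|\cdot\|_*$ is
attained at an endpoint of some $I_i$. By Lemma~\ref{lem_blocks},
\[
\tfrac14\kappa N(M)\,d\leq\|\Psi(p)-\Psi(q)\|\leq6N(M)\,d .
\]
So $Y$ embeds in $V$ with distortion at most $24/\kappa$, and the theorem holds
with $D=25/\kappa$.
\end{proof}

Note that $D$ depends only on $n$, $c$ and the function $\eps(L)$ from
Lemma~\ref{lem_chains}.

\section{Examples}\label{sec_examples}

\subsection{Carnot groups and Lipschitz light maps}
The projection of a Carnot group to its first layer is a uniform chart. Indeed,
it is its own unique weak tangent, and a horizontal curve with constant
projection is constant. Restrictions and finite products of uniform charts are
again uniform charts.

A $1$-Lipschitz map $x:X\to\R$ is \emph{Lipschitz light} \cite{CK13} if there is
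a $C$ such that, for every interval $I$ of length $s$, the $s$-chain components
of $x^{-1}(I)$ have diameter at most $Cs$. Laakso spaces and the admissible
inverse limits of graphs in \cite{CK13} carry such maps.

\begin{lemma}\label{lem_light}
If $x:X\to\R$ is Lipschitz light, then $x$ is a uniform chart and $X$ has
Assouad--Nagata dimension at most $1$.
\end{lemma}

\begin{proof}
An $(L,\eps)$-vertical chain lies in one $\eps R$-chain component of the
preimage of an interval of length $\eps R$. Hence $C\eps\geq1$. The $s$-chain
components of the sets $x^{-1}([is,(i+1)s])$, $i\in\Z$, sorted by the parity of
$i$, form an $s$-cover.
\end{proof}

\subsection{The spaces of Kleiner and Schioppa}
From now on $n$ denotes the topological dimension of $X_\infty$. We recall the
facts that we need from \cite[Secs.~2--5 and 10]{KS}. There are integers
$2\leq m<m_v$, and we put $a=\log m/\log m_v<1$. The complex $Y_j$ is the tiling
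of $\R^n$ by translates of $[0,m^{-j}]\times[0,m_v^{-j}]^{n-1}$. A hyperplane
$\{p_1=t\}$ has \emph{generation} $i$ if $t\in m^{-i}\Z\setminus m^{-(i-1)}\Z$.
\begin{itemize}
\item $X_\infty$ is a quotient of $\R^n$. The quotient map $\pi$ is Lipschitz
for the metric $|p_1-p_1'|+\sum_{i\geq2}|p_i-p_i'|^a$, and the first coordinate
descends to a $1$-Lipschitz function $x_\infty$.
\item All identifications take place within the hyperplanes above. A hyperplane
of generation $i$ splits as $\R\times\R^{n-2}$, where $\R$ is a coordinate axis.
This axis is divided into intervals of length $m_v^{-i}$, grouped into
consecutive triples, and the first two intervals of each triple are identified
by translation. The quotient of the hyperplane is $\Gamma\times\R^{n-2}$, where
the graph $\Gamma$ is a line with a loop attached at each vertex.
\item Suppose $d(\pi(p),\pi(p'))\leq2m^{-j}$. Then one can pass from $p$ to $p'$
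by a bounded number of moves. Each move either stays in a cell of $Y_j$, or is
a jump between identified points of a hyperplane of generation at most $j$.
This is the first corollary of the main proposition of \cite[Sec.~4]{KS}.
\end{itemize}

\begin{proposition}\label{prop_ks}
The function $x_\infty:X_\infty\to\R$ is a uniform chart.
\end{proposition}

\begin{proof}
Take an $(L,\eps)$-vertical chain with $\eps<1\leq L$, and choose $j$ with
$m^{-j-1}<\eps R\leq m^{-j}$. Apply Lemma~\ref{lem_coarsen} with $\tau=\eps$, and
lift the subchain to $\R^n$. We get a sequence of $\lesssim L/\eps$ moves
joining lifts of the two endpoints. All of the moves lie in a slab
$\{|p_1-t|\leq Cm^{-j}\}$.

For a constant $C'$, the slab contains at most one hyperplane of generation at
most $j-C'$. Call it $P$; if there is none, let $P=\{p_1=t\}$. Every move that
is not a jump in $P$ changes the last $n-1$ coordinates by
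$\lesssim m_v^{-j}$. Project all of the moves orthogonally to $P$. This gives
points $z,z'\in P$, whose images in $X_\infty$ are within $\lesssim m^{-j}$ of
the endpoints of the chain. They are joined by jumps in $P$ and by segments of
total Euclidean length
\[
\ell\lesssim(L/\eps)\,m_v^{-j}.
\]

We claim that $d(\pi(z),\pi(z'))\lesssim\ell^a$. This is clear if there are no
jumps. Otherwise, the images of $z$ and $z'$ in $\Gamma\times\R^{n-2}$ are joined
by a path of length $\ell$. A geodesic in $\Gamma$ consists of at most three
pieces: two that lie in single edges, and one that joins two vertices along the
line. Each piece can be replaced by the image of a segment of $\R$ that has the
same endpoints in $\Gamma$ and is at most three times as long. So $\pi(z)$ and
$\pi(z')$ are joined by the images of at most four segments in $P$, each of
length at most $3\ell$. The claim follows.

Since $m_v^{-ja}=m^{-j}\approx\eps R$, we conclude that
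\[
R\lesssim m^{-j}+\ell^a\lesssim(\eps+L^a\eps^{1-a})R .
\]
As $a<1$, this is impossible when $\eps$ is small.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_ks}]
The space $X_\infty$ is doubling, so the embeddings are provided by
Theorem~\ref{thm_embedding} and Proposition~\ref{prop_ks}.

Suppose that the finite subsets of $X_\infty$ embed with bounded distortion in a
superreflexive space $B$. Then $X_\infty$ embeds in an ultrapower of $B$, which
is reflexive and therefore has the Radon--Nikodym property. By \cite{CK09}, if a
PI space bilipschitz embeds in a Banach space with this property, then its
tangent cones at almost every point are bilipschitz to Euclidean spaces. But by
\cite[Thm.~1.1]{KS}, the tangent cones of $X_\infty$ have topological dimension
$n$ and are Ahlfors regular of dimension $1+(n-1)/a>n$. This is a contradiction.
\end{proof}

\end{document}
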